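\documentclass{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\Div}{\mathrm{div\,}}
\newcommand{\tr}{\mathrm{tr\,}}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Point singularities of $p$--harmonic maps:\\ classification and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify isolated singularities of vector valued solutions of
$\Div DW(\nabla u)=0$ in $n$ dimensions, where $W$ is elliptic, isotropic and
homogeneous of degree $p\in(1,n]$. The main example is the $p$--Laplace system.
Either the solution is asymptotic to the radial solution carrying the same
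load, or it is more singular than the fundamental solution by a fixed power of
the radius. This extends to systems the theorems of B\^ocher and of
Kichenassamy and V\'eron. It also shows that the Dirichlet problem with
finitely many point loads has exactly one solution in the natural class, for
every $p\in(1,n]$. This solution has infinite energy, but it minimizes a
modified functional, and it is the limit of the solutions for distributed loads
which concentrate at the given points. No comparison principle is available,
and the proofs rest instead on a relative form of the conservation law for
dilations. An explicit example shows that for each $p<n$ both the
classification and the uniqueness fail without isotropy.
\end{abstract}

\section{Introduction}
A load concentrated at a point produces the simplest singularity that a
solution of an elliptic equation can have. By a theorem of B\^ocher
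\cite{Bo03}, it is the only isolated singularity of a positive harmonic
function. Serrin \cite{Se64,Se65} found the order of growth of such
singularities for quasilinear equations. Kichenassamy and V\'eron \cite{KiVe86}
then proved that a $p$--harmonic function which grows no faster than the
fundamental solution differs from a multiple of it by a bounded function. They
deduced uniqueness for the Dirichlet problem with one Dirac mass, and several
masses were treated in \cite{Ki87} (see, e.g., \cite{FrPi10,MaZa25} for later
developments). All of these works concern a single equation and depend on
Harnack's inequality or the comparison principle.

In this paper we settle the corresponding questions for the $p$--Laplace
system
\begin{equation}\label{plap}
\Div\left(|\nabla u|^{p-2}\nabla u\right)=0,\qquad
u:\Omega\subset\Real^n\to\Real^N,\quad 1<p\le n,
\end{equation}
and for a class of systems which need not even be diagonal.

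For \eqref{plap} with a measure on the right hand side, existence is due to
Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM97}, and potential estimates to
Kuusi and Mingione \cite{KuMi18}. Uniqueness is known when $p=n$
(\cite{DHM00}, see also \cite{GIS97}), and for certain asymptotically linear
systems \cite{BDS16}. The theory of very weak solutions \cite{IwSb94,Le93}
removes unloaded singularities of the order of the fundamental solution when
$p$ is close to $n$. For general $p<n$ we know of no vectorial version of the
theorem of Kichenassamy and V\'eron, and uniqueness appears to have been open
already for \eqref{plap} with two non--parallel loads. Our results on
uniqueness are new for $p<n$. We include $p=n$ because the same proof covers
it.

Let $n\ge2$, let $\Omega\subset\Real^n$ be a bounded domain, and let $W$ be a
convex function on the space $M^{N\times n}$ of real $N\times n$ matrices,
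homogeneous of degree $p$. We call $S=DW$ the \textit{stress}, and we assume
that $W$ is \textit{isotropic}, that is, $W(AQ)=W(A)$ for all $Q\in O(n)$. No
symmetry is required in the target. Given distinct points
$x_1,\ldots,x_k\in\Omega$, vectors $a_1,\ldots,a_k\in\Real^N$ and
$g\in W^{1,p}(\Omega;\Real^N)$, the point load problem is
\begin{equation}\label{BVP}
-\Div S(\nabla u)=\sum_{j=1}^ka_j\,\delta_{x_j}\ \mbox{ in }\Omega,\qquad
u=g\ \mbox{ on }\partial\Omega.
\end{equation}
Here and below $\nabla u$ is the gradient away from the singular points. With
$r=|x|$, the radial solutions have the form $U(x)=b\,\Gamma(r)$,
$b\in\Real^N$, where
\begin{equation}\label{Gamma}
\alpha=\frac{n-p}{p-1},\qquad
\Gamma(r)=\begin{cases}r^{-\alpha}/\alpha,&p<n,\\ -\ln r,&p=n.\end{cases}
\end{equation}
For $b\ne0$ they have infinite energy. We measure the strength of a
singularity at the origin by
\begin{equation}\label{shell}
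e(r)=\int_{B_{2r}\setminus B_r}|\nabla u|^p\,\dif x,
\end{equation}
which for $U$ is a multiple of $r^{-\alpha}$.

Away from the loads, solutions satisfy the conservation law (cf.\ \cite{Gr73})
\begin{equation}\label{Green}
\Div\left[W(\nabla u)\,x-S(\nabla u)^T(\nabla u)\,x\right]=(n-p)\,W(\nabla u).
\end{equation}
Identities of this type were used by Knops and Stuart \cite{KnSt84} to prove
uniqueness of smooth equilibria, and by Bul\'{\i}\v{c}ek and Frehse
\cite{BuFr12} to prove H\"older continuity. We subtract from \eqref{Green} the
same law for the radial solution with the same load. After integration over
spheres the terms of first order in $u-U$ cancel, and those which remain have
a sign, by convexity and isotropy.

In Section \ref{sec:sing} we use this to prove our main result, Theorem
\ref{thm:alt}. There is a $\gamma>0$ such that at an isolated singularity
either $u$ has finite energy relative to $U$, or else
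$e(r)\ge c\,r^{-\alpha-\gamma}$ for all small $r$. In Section \ref{sec:exist}
we deduce that \eqref{BVP} has exactly one solution with finite energy away
from the $x_j$ and with $|\nabla u|$ in weak $L^{n(p-1)/(n-1)}$. We obtain it
by minimizing a renormalized energy (cf.\ \cite{BBH94}). As in the treatment
of cavitation in \cite{NeSi21}, the divergent part of the energy is removed by
a null lagrangian.

In Section \ref{sec:approx} we show that solutions for distributed loads
converge to this solution. Section \ref{sec:plap} gives the pointwise expansion
$u=b\Gamma+c+O(|x|^\sigma)$, $\sigma>0$, for \eqref{plap}, and shows that it
holds whenever the components of $u$ are bounded below. The examples in Section
\ref{sec:ex} show that neither isotropy nor a growth condition can be omitted.

\section{Isolated singularities}\label{sec:sing}
Throughout the paper $1<p\le n$, and $W\in C^1(M^{N\times n})$ satisfies:
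\begin{itemize}
\item[H1:] $W(tA)=t^pW(A)$ for $t\ge0$;
\item[H2:] $W(AQ)=W(A)$ for $Q\in O(n)$;
\item[H3:] for some $\Lambda\ge1$ and all $A\ne B$,
\begin{align*}
(S(A)-S(B)):(A-B)&\ge\Lambda^{-1}(|A|+|B|)^{p-2}|A-B|^2,\\
|S(A)-S(B)|&\le\Lambda(|A|+|B|)^{p-2}|A-B|.
\end{align*}
\end{itemize}
These conditions hold for $W(A)=|A|^p/p$, which gives \eqref{plap}, and more
generally for $W(A)=\sum_i|M_iA|^p$ with finitely many invertible $N\times N$
matrices $M_i$. By H1 we have $S(A):A=pW(A)$.

An \textit{equilibrium} in an open set is a weak solution
$u\in W^{1,p}_{\rm loc}$ of $\Div S(\nabla u)=0$ there. We write $\nu=x/r$,
$u_r=(\nabla u)\nu$ and $\nabla_Tu=\nabla u\,(I-\nu\otimes\nu)$. The mean of
$u$ over $\partial B_r$ is $\bar u(r)$, and $\omega_n$ is the area of the unit
sphere. Up to and including Proposition \ref{prop:Y}, constants depend only on
$n,p,\Lambda$ and any parameter shown as a subscript, and $\simeq$ denotes a
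two--sided bound with such constants.

\subsubsection*{The relative energy density}
Put
\[
W(A|B)=W(A)-W(B)-S(B):(A-B),
\]
\[
q(A,B)=(S(A)-S(B)):(A-B)=W(A|B)+W(B|A).
\]
To estimate these we use the shifted functions of \cite{DiEt08},
\[
\varphi_\lambda(t)=\int_0^t(\lambda+s)^{p-2}s\,\dif s,\qquad\lambda,t\ge0.
\]
They are convex, and
\begin{equation}\label{phi}
\varphi_\lambda(t)\le t\varphi_\lambda'(t)\le\varphi_\lambda(2t),\qquad
\varphi_\lambda(\xi t)\le\max\{\xi^2,\xi^p\}\,\varphi_\lambda(t),\quad\xi>0.
\end{equation}
Since $\varphi_\lambda'(t)y\le\xi t\varphi_\lambda'(t)+y\varphi_\lambda'(y/\xi)$,
it follows that for every $\eta>0$,
\begin{equation}\label{Young}
\varphi_\lambda'(t)\,y\le\eta\,\varphi_\lambda(t)+C_\eta\,\varphi_\lambda(y),
\qquad t,y\ge0.
\end{equation}
We have $|A|+|B|\simeq|B|+|A-B|$ and
$W(A|B)=\int_0^1q(B+t(A-B),B)\,\dif t/t$. Thus H3 gives
\begin{equation}\label{equiv}
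\begin{gathered}
q(A,B)\simeq W(A|B)\simeq\varphi_{|B|}(|A-B|),\\
|S(A)-S(B)|\le C\varphi_{|B|}'(|A-B|).
\end{gathered}
\end{equation}
In particular $W(A)\simeq q(A,0)\simeq|A|^p$. If
$t=\max\{|A-B|,|A'-B|\}$, then $q(A,A')\le Ct\varphi_{|B|}'(t)$, and so
\begin{equation}\label{triangle}
q(A,A')\le C\,[\,q(A,B)+q(A',B)\,].
\end{equation}

\begin{lem}\label{lem:Poinc}
For $v\in W^{1,p}(\partial B_r;\Real^N)$ and $\lambda\ge0$,
\[
\int_{\partial B_r}\varphi_\lambda\left(\frac{|v-\bar v|}{r}\right)\le
C\int_{\partial B_r}\varphi_\lambda(|\nabla_Tv|).
\]
\end{lem}
\begin{proof}
We may take $r=1$ and $v$ smooth. For a.e.\ pair $x,y$ on the sphere, let
$c(t)$, $0\le t\le\pi$, be the half great circle which starts at $x$ and passes
through $y$. By Jensen's inequality,
\[
\varphi_\lambda(|v(x)-v(y)|)\le\frac1\pi\int_0^\pi
\varphi_\lambda\big(\pi|\nabla_Tv(c(t))|\big)\,\dif t.
\]
Now average over $x$ and $y$. For each $t$ the point $c(t)$ is uniformly
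distributed, by rotation invariance. A second use of Jensen's inequality,
together with \eqref{phi}, gives the result.
\end{proof}

Isotropy enters only through the next lemma. By H2 the function
$f(b)=W(b\otimes\nu)$ does not depend on the unit vector $\nu$.

\begin{lem}\label{lem:iso}
Let $|\nu|=1$ and $b\in\Real^N$. Then $S(b\otimes\nu)=Df(b)\otimes\nu$.
Moreover, if $A\in M^{N\times n}$ and $T=A(I-\nu\otimes\nu)$, then
$S(A):T\ge0$, and for $0<\eta<1$,
\begin{equation}\label{tang}
\varphi_{|b|}(|T|)\le\eta\,\varphi_{|b|}(|A-b\otimes\nu|)+C_\eta\,S(A):T.
\end{equation}
\end{lem}
\begin{proof}
Taking $Q=2\nu\otimes\nu-I$ in H2 we get that
$W(b\otimes\nu+H)=W(b\otimes\nu-H)$ whenever $H\nu=0$. Hence
$S(b\otimes\nu):H=0$ for such $H$, which proves the first statement. Since
$A-T=(A\nu)\otimes\nu$, it follows from this and H3 that
\[
S(A):T=q(A,A-T)\ge c\,|A|^{p-2}|T|^2.
\]
Let $t=|A-b\otimes\nu|$. If $|T|\le\eta t$, then \eqref{tang} follows from
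\eqref{phi}. Otherwise $t<|T|/\eta$, and
\[
\eta|A|\le|b|+|T|\le(2+1/\eta)|A|.
\]
In this case
$\varphi_{|b|}(|T|)\le(|b|+|T|)^{p-2}|T|^2\le C_\eta|A|^{p-2}|T|^2$.
\end{proof}

\subsubsection*{The relative conservation laws}
Let $u$ be an equilibrium in a shell $r_1<|x|<r_2$, where
$0\le r_1<r_2\le\infty$. Radial test functions show that the \textit{load}
\begin{equation}\label{load}
a=-\int_{\partial B_r}S(\nabla u)\nu
\end{equation}
is the same for a.e.\ $r$. As $f$ is strictly convex and superlinear, there is
a unique $b$ with $\omega_nDf(b)=a$. We set $U=b\,\Gamma(r)$. Since $f$ is even
and $(\alpha+1)(p-1)=n-1$, Lemma \ref{lem:iso} gives
\begin{equation}\label{SU}
\nabla U=-r^{-\alpha-1}\,b\otimes\nu,\qquad
S(\nabla U)=-\frac{a\otimes\nu}{\omega_nr^{n-1}}.
\end{equation}
Thus $U$ is an equilibrium with the same load as $u$. For a.e.\ $r$ we define
\begin{align*}
d(r)&=r\int_{\partial B_r}q(\nabla u,\nabla U),&
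d^*(r)&=r\int_{\partial B_r}W(\nabla U|\nabla u),\\
\tau(r)&=r\int_{\partial B_r}S(\nabla u):\nabla_Tu,&
Z(r)&=d^*(r)-\tau(r),
\end{align*}
and
\[
P(r)=-\int_{\partial B_r}\big(S(\nabla u)-S(\nabla U)\big)\nu\cdot(u-U).
\]
Note the order of the arguments in $d^*$. We have $S(\nabla U):\nabla_Tu=0$ and
$|\nabla_Tu|\le|\nabla u-\nabla U|$. Hence, by Lemma \ref{lem:iso} and
\eqref{equiv},
\begin{equation}\label{signs}
0\le d^*\le d,\qquad0\le\tau\le Cd.
\end{equation}

\begin{prop}\label{prop:id}
The functions $P$ and $Z$ have locally absolutely continuous representatives,
and
\begin{equation}\label{ids}
-rP'=d,\qquad -rZ'=\alpha d^*=\alpha Z+\alpha\tau.
\end{equation}
\end{prop}
\begin{proof}
The first identity follows on testing the equations for $u$ and $U$ with
$\chi(r)(u-U)$, where $\chi\in C_c^\infty(r_1,r_2)$.

By convexity, $u$ minimizes the energy under compactly supported
perturbations. It is therefore stationary under variations of the independent
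variable:
\[
\int\left[W(\nabla u)I-(\nabla u)^TS(\nabla u)\right]:\nabla X\,\dif x=0
\]
for all smooth $X$ with compact support in the shell. The choice $X=\chi(r)x$
gives the integrated form of \eqref{Green}, namely
\begin{equation}\label{Hlaw}
-H_u'(r)=(n-p)\int_{\partial B_r}W(\nabla u),
\end{equation}
where
\[
H_u(r)=r\int_{\partial B_r}\left[S(\nabla u)\nu\cdot u_r-W(\nabla u)\right]
=(p-1)\,r\int_{\partial B_r}W(\nabla u)-\tau(r).
\]
The same holds for $U$, with $0$ in place of $\tau$. Now $U_r$ is constant on
$\partial B_r$ and the two loads agree, so
\[
\int_{\partial B_r}S(\nabla u):\nabla U=-a\cdot U_r
=\int_{\partial B_r}S(\nabla U):\nabla U=p\int_{\partial B_r}W(\nabla U).
\]
Inserting this in the definition of $d^*$, we get that
\[
d^*(r)=(p-1)\,r\int_{\partial B_r}\left[W(\nabla u)-W(\nabla U)\right].
\]
Hence $Z=H_u-H_U$, and \eqref{Hlaw} gives $-rZ'=\frac{n-p}{p-1}\,d^*$.
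\end{proof}

The second identity in \eqref{ids} says that $r^\alpha Z$ is monotone, and
$\alpha$ is exactly the exponent of the fundamental solution. Adding a small
multiple of $P$ improves this exponent.

\begin{prop}\label{prop:Y}
There are constants $\kappa,\gamma,C_1>0$, depending only on $n,p,\Lambda$,
such that $Y=Z+\kappa P$ has the following properties:
\begin{enumerate}
\item $|Y|\le C_1d$ a.e.;
\item $-rY'\ge\kappa d\ge\gamma|Y|$ a.e.;
\item $r^{\alpha+\gamma}Y(r)$ is nonincreasing.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $r$ and write $\varphi=\varphi_\lambda$, where $\lambda$ is the value of
$|\nabla U|$ on $\partial B_r$. Because the loads agree, $u-U$ may be replaced
by $u-\bar u$ in the definition of $P$. Thus
\[
|P|\le Cr\int_{\partial B_r}\varphi'(|\nabla u-\nabla U|)\,\frac{|u-\bar u|}{r}
\le\frac\eta2\,d+C_\eta\,r\int_{\partial B_r}\varphi(|\nabla_Tu|),
\]
by \eqref{equiv}, \eqref{Young} and Lemma \ref{lem:Poinc}. To the last term we
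apply \eqref{tang}, with $U_r$ in place of $b$ and a sufficiently small
parameter. This yields
\begin{equation}\label{Pest}
|P|\le\eta\,d+K_\eta\,\tau
\end{equation}
for every $\eta>0$. Fix $\eta$ with $\alpha\eta\le\frac12$, and put
$\kappa=1/K_\eta$. The first property follows from \eqref{signs} and
\eqref{Pest}. Let $\gamma=\kappa/(2C_1)$. By \eqref{ids} we have
$-rY'=\alpha d^*+\kappa d$, which gives the second. Finally,
\[
-rY'-\alpha Y=\alpha\tau+\kappa d-\alpha\kappa P\ge\frac\kappa2\,d\ge\gamma Y,
\]
which gives the third.
\end{proof}

\subsubsection*{Asymptotic behaviour at the singularity}
From now on $\gamma$ is the exponent in Proposition \ref{prop:Y}, and other
constants may depend on the solution or on the data.

\begin{thm}\label{thm:alt}
Assume H1--H3. Let $u$ be an equilibrium in $B_R\setminus\{0\}$ with load $a$,
and let $U$ be the radial solution with the same load. Then exactly one of the
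following holds.
\begin{enumerate}
\item[(i)] As $r\to0$,
\begin{equation}\label{finite}
\int_{B_r}W(\nabla u|\nabla U)\,\dif x=O(r^\gamma).
\end{equation}
\item[(ii)] There is a $c>0$ such that $e(r)\ge c\,r^{-\alpha-\gamma}$ for all
small $r$.
\end{enumerate}
In case (i) we have $e(r)=O(r^{-\alpha})$, the stress is integrable near the
origin, and $-\Div S(\nabla u)=a\,\delta_0$ in $B_R$. If moreover $a=0$, then
$u$ is an equilibrium in all of $B_R$.
\end{thm}
\begin{proof}
Suppose that $Y(r_0)>0$ for some $r_0$. By Proposition \ref{prop:Y},
$C_1d(r)\ge Y(r)\ge c\,r^{-\alpha-\gamma}$ for a.e.\ $r<r_0$. On the other
hand, \eqref{triangle} with $B=0$ gives
\[
\int_r^{2r}d(s)\,\frac{\dif s}{s}
=\int_{B_{2r}\setminus B_r}q(\nabla u,\nabla U)\,\dif x
\le C\left(e(r)+r^{-\alpha}\right).
\]
Hence (ii) holds.

Otherwise $Y\le0$ on $(0,R)$. The second property in Proposition \ref{prop:Y}
then shows that $r^{-\gamma}|Y|$ is nondecreasing, and that for $0<\rho<r$,
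\[
\kappa\int_{B_r\setminus B_\rho}q(\nabla u,\nabla U)\,\dif x
\le Y(\rho)-Y(r)\le|Y(r)|.
\]
Letting $\rho\to0$ we obtain (i).

In case (i), \eqref{triangle} with $A'=0$ and $B=\nabla U$ gives
$e(r)=O(r^{-\alpha})$, so (ii) fails. By H\"older's inequality the integral of
$|\nabla u|^{p-1}$ over $B_{2r}\setminus B_r$ is $O(r)$, so the stress is
integrable. By \eqref{load},
\[
\int_{B_R}S(\nabla u):\nabla\psi\,\dif x=a\cdot\psi(0)
\]
for test functions $\psi$ which are constant near $0$. Any test function can
be made equal to $\psi(0)$ near $0$ by changing it on an arbitrarily small
ball, with a uniform bound on the gradient. Hence the identity holds for all
$\psi$. If $a=0$, then $U=0$ and \eqref{finite} says that $\nabla u\in L^p$
near $0$. Since $n\ge2$, it follows that $u\in W^{1,p}_{\rm loc}(B_R)$.
\end{proof}

By Caccioppoli's inequality,
$e(r)\le Cr^{-p}\int_{B_{4r}\setminus B_{r/2}}|u|^p\,\dif x$. Therefore case
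(i) occurs whenever
\begin{equation}\label{ptgrowth}
|u(x)|=o\left(|x|^{-\alpha-\gamma/p}\right)\quad\mbox{as }x\to0.
\end{equation}
The function $Y$ also determines the far field.

\begin{coro}
Let $u$ be an equilibrium in $\{|x|>R\}$ with
$\liminf_{r\to\infty}r^{-\gamma}e(r)=0$. Then
\[
\int_{|x|>r}W(\nabla u|\nabla U)\,\dif x=O(r^{-\alpha-\gamma})
\quad\mbox{as }r\to\infty.
\]
\end{coro}
\begin{proof}
If $Y(r_0)<0$, then $-Y(r)\ge c\,r^\gamma$ for $r>r_0$. As in the previous
proof, this gives $e(r)\ge c\,r^\gamma$ for large $r$, which is excluded. Hence
$Y\ge0$, and
$\kappa\int_r^\infty d(s)\,\dif s/s\le Y(r)=O(r^{-\alpha-\gamma})$.
\end{proof}

\section{Existence and uniqueness for the point load problem}\label{sec:exist}
We return to \eqref{BVP}. Fix $R>0$ such that the balls $B_{2R}(x_j)$ have
disjoint closures contained in $\Omega$. For $0<r\le R$ let
\[
\Omega_r=\Omega\setminus\bigcup_j\overline{B_r(x_j)}.
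\]
A subscript $j$ indicates a quantity of Section \ref{sec:sing} centred at
$x_j$. In particular $U_j=b_j\Gamma(|x-x_j|)$, where $\omega_nDf(b_j)=a_j$. The
admissible set is
\[
\A=\left\{u\,:\,\zeta(u-g)\in W_0^{1,p}(\Omega;\Real^N)
\mbox{ for all }\zeta\in C^\infty(\Real^n)
\mbox{ vanishing near the }x_j\right\}.
\]
For $u\in\A$ we put
\[
\hat E_r(u)=\int_{\Omega_r}W(\nabla u)\,\dif x-\sum_ja_j\cdot\bar u_j(r)
+\frac{p-1}{p}\,\Gamma(r)\sum_ja_j\cdot b_j.
\]
By \eqref{SU}, the null lagrangian $S(\nabla U_j):\nabla v$ has integral
$a_j\cdot(\bar v_j(r)-\bar v_j(\rho))$ over $B_\rho(x_j)\setminus B_r(x_j)$.
Using this for $v=u$ and $v=U_j$, we get that for $r<\rho\le R$,
\begin{equation}\label{Emono}
\hat E_r(u)-\hat E_\rho(u)=\sum_j\int_{B_\rho(x_j)\setminus B_r(x_j)}
W(\nabla u|\nabla U_j)\,\dif x\ge0.
\end{equation}
We can thus define the \textit{modified energy}
\begin{equation}\label{Ehat}
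\hat E(u)=\lim_{r\to0}\hat E_r(u)=\sup_{0<r\le R}\hat E_r(u)\in(-\infty,\infty].
\end{equation}

\begin{prop}\label{prop:exist}
The functional $\hat E$ has a minimizer over $\A$. Every minimizer is an
equilibrium in $\Omega\setminus\{x_1,\ldots,x_k\}$, has load $a_j$ at $x_j$,
and is in case (i) of Theorem \ref{thm:alt} there.
\end{prop}
\begin{proof}
By \eqref{Emono}, $\hat E$ is finite on any element of $\A$ which equals $U_j$
near each $x_j$. Fix $r$. The restriction of $u\in\A$ to $\Omega_r$ can be
extended into the holes, with the $L^p$ norm of the gradient increased by at
most a fixed factor. The extension belongs to $g+W_0^{1,p}(\Omega)$, so by the
Poincar\'e and trace inequalities,
\[
\|u\|_{L^p(\Omega_r)}+\sum_j|\bar u_j(r)|\le
C_r\left(1+\|\nabla u\|_{L^p(\Omega_r)}\right).
\]
Hence $\hat E_r$ is coercive in $W^{1,p}(\Omega_r)$, and by convexity it is
weakly lower semicontinuous. Since $\hat E_r\le\hat E$, a minimizing sequence
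has a subsequence which converges weakly, in every $W^{1,p}(\Omega_r)$, to some
$u\in\A$. Then $\hat E_r(u)\le\inf\hat E$ for all $r$, so $u$ is a minimizer.

Let $u$ be any minimizer, and let $\psi\in C_c^\infty(\Omega;\Real^N)$ be
constant near each $x_j$. Differentiating $\hat E(u+t\psi)$ at $t=0$ we obtain
\[
\int_\Omega S(\nabla u):\nabla\psi\,\dif x=\sum_ja_j\cdot\psi(x_j).
\]
Thus $u$ is an equilibrium with the stated loads. By \eqref{Emono},
$W(\nabla u|\nabla U_j)$ is integrable near $x_j$. So $e_j(r)=O(r^{-\alpha})$,
which excludes case (ii).
\end{proof}

To compare two solutions we need the following estimate, in which $d_j[u]$
denotes the function $d$ formed from $u$ and $U_j$.

\begin{lem}\label{lem:comp}
Let $0<r_0<R$, and let $u,v\in\A$ be equilibria in $\Omega_{r_0}$ which both
have load $a_j$ around each $x_j$. Then for a.e.\ $r\in(r_0,R)$,
\[
\int_{\Omega_r}q(\nabla u,\nabla v)\,\dif x\le
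C\sum_j\big(d_j[u](r)+d_j[v](r)\big),
\]
where $C$ depends only on $n,p,\Lambda$.
\end{lem}
\begin{proof}
Test both equations with $w=u-v$ times a cut--off function which is radial near
each $x_j$. For a.e.\ $r$ this gives
\[
\int_{\Omega_r}q(\nabla u,\nabla v)\,\dif x=-\sum_j\int_{\partial B_r(x_j)}
\big(S(\nabla u)-S(\nabla v)\big)\nu\cdot(w-\bar w_j),
\]
where the means could be subtracted because the loads agree. On
$\partial B_r(x_j)$ let $\lambda=|\nabla U_j|$ and
$t=\max\{|\nabla u-\nabla U_j|,|\nabla v-\nabla U_j|\}$. Then
$|S(\nabla u)-S(\nabla v)|\le C\varphi_\lambda'(t)$ and $|\nabla_Tw|\le2t$. By
\eqref{Young} and Lemma \ref{lem:Poinc}, the $j$th term is at most
$Cr\int_{\partial B_r(x_j)}\varphi_\lambda(t)$. The result follows from
\eqref{equiv}.
\end{proof}

\begin{thm}\label{thm:unique}
Assume H1--H3. There is exactly one $u\in\A$ which is an equilibrium in
$\Omega\setminus\{x_1,\ldots,x_k\}$, has load $a_j$ at $x_j$, and satisfies
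\begin{equation}\label{growth}
\liminf_{r\to0}r^{\alpha+\gamma}e_j(r)=0,\qquad j=1,\ldots,k.
\end{equation}
It is the unique minimizer of $\hat E$ over $\A$, it solves \eqref{BVP} in the
sense of distributions, and $|\nabla u|$ belongs to weak $L^{m_*}(\Omega)$,
where $m_*=n(p-1)/(n-1)$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:exist} and Theorem \ref{thm:alt}, every minimizer of
$\hat E$ has the properties in the first sentence and solves \eqref{BVP}. Let
$u$ and $v$ both have these properties. By \eqref{growth} they are in case (i)
at each $x_j$, so
\[
\int_0^R\sum_j\big(d_j[u](r)+d_j[v](r)\big)\,\frac{\dif r}{r}<\infty.
\]
The left hand side in Lemma \ref{lem:comp} is therefore integrable with respect
to $\dif r/r$ on $(0,R)$. As it is nonnegative and nonincreasing, it vanishes.
Hence $\nabla u=\nabla v$, and the boundary condition gives $u=v$.

If $p=n$, then $\varphi_\lambda(t)\ge t^n/n$, so $\nabla u-\nabla U_j\in L^n$
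near $x_j$, and the last statement follows. If $p<n$, then
$\int_{\Omega_r}|\nabla u|^p\le Cr^{-\alpha}$, and so
\[
|\{|\nabla u|>t\}|\le C\left(r^n+t^{-p}r^{-\alpha}\right).
\]
For large $t$ we take $r=t^{-1/(\alpha+1)}$, which makes both terms equal to
$t^{-m_*}$.
\end{proof}

The growth condition can be replaced by the integrability which is customary
for measure data. Note that $m_*=np/(n+\alpha)$, so the exponent $m$ below is
strictly smaller than $m_*$.

\begin{coro}\label{coro:unique}
Let $m=\max\{p-1,\,np/(n+\alpha+\gamma)\}$. Then \eqref{BVP} has exactly one
distributional solution $u\in\A$ with $|\nabla u|\in L^m(\Omega)$. In
particular it has exactly one in $\A$ with $|\nabla u|$ in weak
$L^{m_*}(\Omega)$.
\end{coro}
\begin{proof}
Existence is contained in Theorem \ref{thm:unique}. Any such solution is an
equilibrium away from the $x_j$, with loads $a_j$. The Caccioppoli and
Sobolev--Poincar\'e inequalities give
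\[
\left(\frac1{|B|}\int_B|\nabla u|^p\right)^{1/p}\le
C\left(\frac1{|2B|}\int_{2B}|\nabla u|^s\right)^{1/s}
\]
for some $s<p$, whenever $2B\subset\Omega\setminus\{x_1,\ldots,x_k\}$. A
reverse H\"older inequality of this kind then holds for every $s>0$ (see
\cite[Chapter 6]{Gi03}). Taking $s=m$ and covering a shell by a bounded number
of balls, we get that $e_j(r)=o(r^{n-np/m})$. This implies \eqref{growth}.
\end{proof}

\section{Approximation by distributed loads}\label{sec:approx}
Let $h_\eps\in L^\infty(\Omega;\Real^N)$ satisfy, for some fixed $M$,
\begin{equation}\label{heps}
h_\eps=0\mbox{ in }\Omega_\eps,\qquad|h_\eps|\le M\eps^{-n},\qquad
\int_{B_\eps(x_j)}h_\eps\,\dif x=a_j.
\end{equation}
The values of $h_\eps$ need not be parallel to $a_j$. Let $u_\eps$ be the
minimizer of $\int_\Omega[W(\nabla v)-h_\eps\cdot v]\,\dif x$ over
$g+W_0^{1,p}(\Omega;\Real^N)$. The next result is a form of Saint--Venant's
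principle: in the limit only the resultants $a_j$ matter.

\begin{thm}\label{thm:approx}
Let $u$ be the solution in Theorem \ref{thm:unique}. Under \eqref{heps},
$u_\eps\to u$ in $W^{1,p}(\Omega_r)$ as $\eps\to0$, for every $r\in(0,R]$.
\end{thm}
\begin{proof}
Constants in this proof are independent of $\eps$. Let $s=np/(n-p)$ if $p<n$,
and let $s$ be large if $p=n$. We test the equation for $u_\eps$ with
$u_\eps-g$, and use the Sobolev embedding into $L^s$ and the bound
$\|h_\eps\|_{L^{s/(s-1)}}\le C\eps^{-n/s}$. This gives
\[
\int_\Omega|\nabla u_\eps|^p\,\dif x\le C\eps^{-\frac{np}{s(p-1)}}
\le C\eps^{-\alpha-\gamma/2}.
\]
In the shell $\eps<|x-x_j|<2R$ the map $u_\eps$ is an equilibrium with load
$a_j$. Let $Y_j$ be the corresponding function from Proposition \ref{prop:Y}.
By the last estimate and the first property there,
$Y_j\le C\eps^{-\alpha-\gamma/2}$ at some radius in $(\eps,2\eps)$. By the
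third property,
\begin{equation}\label{Yupper}
Y_j(\rho)\le C\eps^{\gamma/2}\rho^{-\alpha-\gamma},\qquad2\eps<\rho<R.
\end{equation}
Put $D(r)=\int_{\Omega_r}q(\nabla u_\eps,\nabla u)\,\dif x$. Since $Y_j$ is
nonincreasing, the first property and \eqref{triangle} give
\begin{equation}\label{Ylower}
-Y_j(R/2)\le C\int_{R/2}^Rd_j[u_\eps](r)\,\frac{\dif r}{r}\le C\,(1+D(R/2)).
\end{equation}
Now let $\rho_\eps=\eps^{\gamma/(2\alpha+2\gamma)}$. For small $\eps$ we have
$2\eps<\rho_\eps<R/2$, and $Y_j(\rho_\eps)\le C$ by \eqref{Yupper}. Lemma
\ref{lem:comp}, the second property, and \eqref{Ylower} yield
\[
\int_{\rho_\eps}^{R/2}D(r)\,\frac{\dif r}{r}\le
C+C\sum_j\big(Y_j(\rho_\eps)-Y_j(R/2)\big)\le C\,(1+D(R/2)).
\]
As $D$ is nonincreasing, it follows that
$D(r)\ln(r/\rho_\eps)\le C(1+D(R/2))$ for $\rho_\eps<r\le R/2$. The case
$r=R/2$ shows that $D(R/2)$ stays bounded as $\eps\to0$. Hence $D(r)\to0$ for
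each fixed $r$. By H3, together with H\"older's inequality if $p<2$, we get that
$\nabla u_\eps\to\nabla u$ in $L^p(\Omega_r)$. Poincar\'e's inequality
completes the proof.
\end{proof}

\section{B\^ocher's theorem for the $p$--Laplace system}\label{sec:plap}
In this section $W(A)=|A|^p/p$, so that $a=\omega_n|b|^{p-2}b$. We use two known
estimates for a solution of \eqref{plap} in a ball $2B$, where $B$ has radius
$\rho$. First (\cite{Uh77,To83,AcFu89}), for some $\beta>0$,
\begin{equation}\label{C1beta}
\sup_B|\nabla u|+\rho^\beta[\nabla u]_{C^{0,\beta}(B)}\le
C\left(\frac1{|2B|}\int_{2B}|\nabla u|^p\right)^{1/p}.
\end{equation}
Second, for every $s>0$,
\begin{equation}\label{supest}
\sup_B|u|\le C_s\left(\frac1{|2B|}\int_{2B}|u|^s\right)^{1/s}.
\end{equation}
For $s=p$ this is \cite[Theorem 1.1]{BDNS24}, and smaller exponents follow by
the usual interpolation and iteration (see \cite[Chapter 7]{Gi03}).

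\begin{thm}\label{thm:Bocher}
Let $u:B_R\setminus\{0\}\to\Real^N$ be a solution of \eqref{plap}. Assume that
either
\begin{enumerate}
\item[(a)] $u$ satisfies the growth condition \eqref{ptgrowth}, or
\item[(b)] the values of $u$ lie in a translate of a closed convex cone which
contains no line, as happens when every component of $u$ is bounded below.
\end{enumerate}
Then there are $b,c\in\Real^N$ and $\sigma>0$ such that, as $x\to0$,
\begin{equation}\label{expansion}
|u-b\,\Gamma-c|+|x|\,|\nabla(u-b\,\Gamma)|=O(|x|^\sigma).
\end{equation}
Moreover $-\Div(|\nabla u|^{p-2}\nabla u)=\omega_n|b|^{p-2}b\,\delta_0$ in
$B_R$, and the singularity is removable if $b=0$.
\end{thm}
\begin{proof}
\textit{Step 1: (b) implies (a).} After adding a constant, $u$ takes values in
the cone itself. The dual cone has interior points, so there is a basis
$z_1,\ldots,z_N$ of $\Real^N$ with $z_i\cdot y\ge|y|$ on the cone. The functions
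$\ell_i=1+z_i\cdot u$ are then comparable to $V=1+|u|$, and
$\sum_i|\nabla\ell_i|^2$ is comparable to $|\nabla u|^2$.

Fix $\theta\in(0,p-1)$, and for $L\ge1$ let $G(t)=t^{-\theta}(1+t/L)^{1-p}$.
Then $-G'(t)\ge\theta G(t)/t$, and $G(\ell_i)$ is comparable to $G(V)$,
uniformly in $L$. We test \eqref{plap} with $\zeta^p\sum_iG(\ell_i)z_i$, where
$0\le\zeta\in C_c^\infty(B_R\setminus\{0\})$. By H\"older's inequality,
\[
\int\zeta^p\,|\nabla u|^p\,\frac{G(V)}{V}\,\dif x\le
C_\theta\int|\nabla\zeta|^p\,G(V)\,V^{p-1}\,\dif x.
\]
Here $G(V)V^{p-1}\le L^{p-1}$, and a point has zero $p$--capacity. So the
inequality remains true for a cut--off function $\zeta\in C_c^\infty(B_R)$ equal
to $1$ on $B_{R/2}$. Its right hand side is then bounded independently of $L$,
because $V$ is bounded on the support of $\nabla\zeta$. Letting $L\to\infty$ we
get that $V^{(p-1-\theta)/p}\in W^{1,p}(B_{R/2})$.

Since $\theta$ can be arbitrarily small, Sobolev's inequality shows that
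$u\in L^s(B_{R/2})$ for every $s>0$ with $n/s>\alpha$. By \eqref{supest},
$|u(x)|\le C_s|x|^{-n/s}$ for all such $s$, which implies (a).

\textit{Step 2: linearization.} Under (a) we are in case (i) of Theorem
\ref{thm:alt}. This gives the equation in $B_R$. If $b=0$, it also gives
removability, and then \eqref{expansion} follows from \eqref{C1beta}.

Let $b\ne0$ and $w=u-U$. By \eqref{finite}, the gradients of the solutions
$r^\alpha u(rx)$ converge to $\nabla U$ in
$L^p_{\rm loc}(\Real^n\setminus\{0\})$ as $r\to0$. By \eqref{C1beta} they are
locally bounded in $C^{0,\beta}$, so they converge locally uniformly. Hence
$|\nabla w|=o(|\nabla U|)$ as $x\to0$. With $z=b/|b|$, Taylor's formula gives
\[
S(\nabla u)-S(\nabla U)=|b|^{p-2}r^{\alpha+2-n}
\left[\nabla w+(p-2)(z\cdot w_r)\,z\otimes\nu+o(|\nabla w|)\right].
\]
We now regard $w$ as a function of $t=-\ln r$ and of a point on the unit
sphere, and use a dot for $\partial/\partial t$. Let $K=I+(p-2)\,z\otimes z$,
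which is positive definite. With integrals over the unit sphere, set
\[
X^2=\int K\dot w\cdot\dot w,\qquad F=X^2+\int|\nabla_{\mathbb S}w|^2,\qquad
H=\int K(w-\bar w)\cdot(w-\bar w),
\]
and let $J=|b|^{2-p}r^{-\alpha}P$. By Poincar\'e's inequality on the sphere,
$F\ge X^2+\lambda H$, where $\lambda=(n-1)/\max\{1,p-1\}$. The expansion of the
stress shows that, as $t\to\infty$,
\[
|b|^{2-p}r^{-\alpha}d=F+o(F),\qquad J=\int K\dot w\cdot(w-\bar w)+o(F).
\]
Thus $\dot H=2J+o(F)$, and $\dot J=\alpha J+F+o(F)$ by \eqref{ids}.

\textit{Step 3: decay.} Let $\Phi=J-\frac\alpha2H$. Then
\begin{equation}\label{Phidot}
\dot\Phi=F+o(F),\qquad|\Phi|\le CF.
\end{equation}
The number $\mu=\alpha+\sqrt{\alpha^2+4\lambda}$ exceeds $2\alpha$ and satisfies
$\mu/4-\alpha/2=\lambda/\mu$. Therefore
\[
\Phi\le X\sqrt H-\frac\alpha2H+o(F)\le\frac{X^2+\lambda H}{\mu}+o(F)
\le\frac F\mu+o(F).
\]
Fix $\mu'\in(2\alpha,\mu)$. For large $t$ we have $\dot\Phi\ge\mu'\Phi$. But
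$|\Phi|\le CF=o(\mathrm{e}^{2\alpha t})$, so $\Phi\le0$ for large $t$. By
\eqref{Phidot} we then have $\dot\Phi\ge F/2\ge2\sigma|\Phi|$ for some
$\sigma>0$, and hence
\[
\int_t^\infty F\le2|\Phi(t)|=O(\mathrm{e}^{-2\sigma t}).
\]
It follows that $\bar w$ has a limit $c$, and that the mean of
$|w-c|^2+r^2|\nabla w|^2$ over $B_{4r}\setminus B_{r/2}$ is $O(r^{2\sigma})$.

Finally, $w$ solves the linear system in divergence form whose coefficients are
$\int_0^1DS(\nabla U+s\nabla w)\,\dif s$. After rescaling to
$B_4\setminus B_{1/2}$ and normalizing, these coefficients are elliptic and
bounded in $C^{0,\beta}$, uniformly for small $r$. The interior Schauder
estimate now gives \eqref{expansion}.
\end{proof}

\section{Examples}\label{sec:ex}
In both examples $N=n$, $\Omega=B_1$, $g(x)=x$ and the load at the origin is
zero. Thus $u(x)=x$ is a solution of \eqref{BVP}. We look for a second solution
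of the form $r^{-s}\nu$, as in De Giorgi's example \cite{DG68}. For singular
solutions of other kinds, see \cite{Se64b} (linear equations with measurable
coefficients), \cite{SvYa02} (convex integrands) and \cite{CoTi22} (the
$p$--Laplace equation).

\begin{example}\label{ex:iso}
We show that H2 cannot be omitted for any $1<p<n$. Let $l=n-1-\alpha$. Choose
$c>0$ so small that $-1<cl<\alpha$, and put $\eta=c(\alpha-cl)>0$. Define
\[
L(A)=\tfrac12(A+A^T)+c\,(\tr A)I,\qquad
W_2(A)=\tfrac12|L(A)_-|^2+\tfrac\eta2|A|^2,
\]
where $L_-$ is the projection of $L$ onto the cone of negative semidefinite
matrices. Then $W_2$ is uniformly convex and positively homogeneous of degree
$2$, with Lipschitz gradient
\[
DW_2(A)=L(A)_-+c\,(\tr L(A)_-)I+\eta A.
\]
Let $W=W_2^{p/2}$. At a.e.\ $A$, Euler's relation and the Cauchy--Schwarz
inequality give $(DW_2:B)^2\le2W_2\,D^2W_2[B,B]$. So $D^2W$ lies between
$\min\{1,p-1\}$ and $\max\{1,p-1\}$ times $\frac p2W_2^{p/2-1}D^2W_2$. Hence $W$
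satisfies H1 and H3.

Now take $u=r^{-\alpha}\nu$. Then
\[
\nabla u=r^{-\alpha-1}\left[I-(\alpha+1)\,\nu\otimes\nu\right],\qquad
L(\nabla u)_-=r^{-\alpha-1}(cl-\alpha)\,\nu\otimes\nu.
\]
By the choice of $\eta$, the multiples of $I$ in $DW_2(\nabla u)$ cancel.
Therefore $S(\nabla u)$ is a constant multiple of $r^{1-n}\,\nu\otimes\nu$. This
field is divergence free for $r>0$, and its load is zero because $\nu$ has mean
zero. As it is integrable, $\Div S(\nabla u)=0$ in $B_1$ in the sense of
distributions.

Here $e(r)$ is a positive multiple of $r^{-\alpha}$, so neither alternative of
Theorem \ref{thm:alt} holds. Moreover $u=x$ on $\partial B_1$ and $|\nabla u|$
is in weak $L^{m_*}$, so the uniqueness in Theorem \ref{thm:unique} and
Corollary \ref{coro:unique} fails as well. For $n=3$ and $p=2$ one can take
$c=\frac12$ and $\eta=\frac14$, and $u$ is the inversion $x/|x|^2$.
\end{example}

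\begin{example}\label{ex:growth}
The second alternative of Theorem \ref{thm:alt} occurs for \eqref{plap}. Indeed
$r^{-s}\nu$ is a solution for $r>0$ when $s[(p-1)s-(n-p)]=n-1$, and this holds
for $s=\alpha+1$. The load is zero and $e(r)$ is a positive multiple of
$r^{-\alpha-p}$. Thus \eqref{growth} cannot be omitted from Theorem
\ref{thm:unique}, and $\gamma$ cannot exceed $p$. The stress is of order
$r^{2-n-p}$, so for $p<2$ this map is even a distributional solution in $B_1$.
In that range the exponent $m$ in Corollary \ref{coro:unique} cannot be replaced
by $p-1$.
\end{example}

\section{Concluding Remarks}
Sections \ref{sec:sing}--\ref{sec:approx} use no maximum principle and no
pointwise estimates, which is why they apply to non--diagonal systems.
Homogeneity gives the cancellation in Proposition \ref{prop:id}. Isotropy gives
the radial solutions and the control of the tangential derivatives in Lemma
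\ref{lem:iso}. In Example \ref{ex:iso} this control is lost, since there
$S(\nabla u):\nabla_Tu=0$ although $\nabla_Tu\ne0$.

We have not found the best value of $\gamma$, and we do not describe the
solutions in case (ii) of Theorem \ref{thm:alt}. The method also depends on the
loads being isolated, because \eqref{Green} acquires a source term where loads
are present. It therefore gives no information on uniqueness for general vector
measures.

\end{document}
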